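\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Surface subgroups with prescribed quotients in uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E40; Secondary 20E18, 20F67, 22D05}
\keywords{Surface subgroups, uniform lattices, profinite topology, Anosov subgroups, hyperbolic groups, totally disconnected groups}

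\begin{document}

\begin{abstract}
Let $G$ be a uniform lattice in a noncompact semisimple Lie group. We show that each finite quotient of $G$ is the image of an Anosov surface subgroup. In real rank one, so is each quotient by an infinite normal subgroup. If $G$ is arithmetic with finite congruence kernel, then a single surface subgroup maps onto all finite quotients of $G$. The construction also works in totally disconnected groups. We deduce that if two groups act geometrically on the same hyperbolic space and one of them contains a quasiconvex surface subgroup, then so does the other.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{surface group} is the fundamental group of a closed orientable surface of genus at least two. Kahn--Markovi\'c \cite{KM12} found surface subgroups in all cocompact Kleinian groups. Their method was extended to other uniform lattices by Hamenst\"adt \cite{Ham15}, Kahn--Rao \cite{KR26} and Kahn--Labourie--Mozes \cite{KLM24}, and to cusped hyperbolic $3$-manifolds by Kahn--Wright \cite{KW21}. Gromov's question whether every one-ended hyperbolic group has a surface subgroup remains open.

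Once surface subgroups exist, one wants to know how much of the ambient group they see. Lafont--Rao--Sun \cite{LRS26} recently showed that each finite quotient of a lattice in $\PSL_2(\mathbb C)$ is the image of a surface subgroup. In this paper, we prove this for uniform lattices in all semisimple groups, and we also realize infinite quotients. Throughout, \emph{Anosov} refers to a minimal parabolic subgroup; in rank one it means convex cocompact.

\begin{theorem}\label{main}
Let $L$ be a connected noncompact semisimple Lie group with finite center, let $G<L$ be a uniform lattice, and let $\rho\colon G\to F$ be an epimorphism. Assume either that $F$ is finite, or that $L$ has real rank one and $\ker\rho$ is infinite. Then $G$ contains an Anosov surface subgroup $H$ with $\rho(H)=F$.
\end{theorem}

The theorem does not require the flip assumption of \cite{KLM24}. In particular it applies to $\SL_3(\R)$, where Luo--Yu \cite[Question~1.2]{LY26} ask whether every uniform lattice has a surface subgroup. Margulis's normal subgroup theorem \cite{Mar91} gives the following form, which is the same in all ranks.

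\begin{corollary}
Suppose in addition that $L$ has trivial center and no compact factor, and that $G$ is irreducible. Then for every nontrivial normal subgroup $N\lhd G$ there is an Anosov surface subgroup $H<G$ with $G=HN$.
\end{corollary}

In a Kleinian lattice, finitely generated subgroups are separable, so $H$ must depend on the finite quotient. For many arithmetic lattices one subgroup serves for all finite quotients.

\begin{theorem}\label{dense}
Let $\mathbf G$ be a simply connected, almost $\Q$-simple, $\Q$-anisotropic group with $\mathbf G(\R)$ noncompact, and let $G<\mathbf G(\Q)$ be an arithmetic subgroup. Then $G$ contains an Anosov surface subgroup that is dense in the congruence topology. If the congruence kernel is finite, then $G$ contains an Anosov surface subgroup that maps onto every finite quotient of $G$.
\end{theorem}

The congruence kernel is finite, for example, for spin groups of anisotropic quadratic forms in at least eight variables over number fields, when the total real rank is at least two \cite{Kne79}. Profinitely dense free subgroups were used by Margulis--Soifer \cite{MS81} to produce maximal subgroups of infinite index. In these examples, Theorem~\ref{dense} produces such maximal subgroups containing a surface group.

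We then apply the construction to Gromov's question. An isometric action is \emph{geometric} if it is proper and cocompact.

\begin{theorem}\label{model}
Suppose that two groups act geometrically on the same proper geodesic Gromov hyperbolic space. If one of them contains a quasiconvex surface subgroup, then so does the other.
\end{theorem}

The essential case is that of a totally disconnected isometry group. There we need no simplicity or mixing assumption.

\begin{theorem}\label{td}
Let $L$ be a second countable, totally disconnected, locally compact group acting continuously and properly on a connected, locally finite hyperbolic graph, and let $G<L$ be a uniform lattice. If $L$ contains a surface subgroup whose orbit map is a quasi-isometric embedding, then so does $G$. If moreover every proper open subgroup of $L$ is compact, then this subgroup of $G$ can be chosen to map onto any given finite quotient of $G$.
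\end{theorem}

All these results come from one construction. We look for a finite approximate orbit of a surface group in $L/G$, a point of view due to Bowen \cite{Bow09}, who carried it out for free groups. The surface is built from right-angled hexagons, whose sides are alternately seams and pieces of cuffs. Crossing a seam moves a point of $L/G$ by the given action, composed with a small random error. Our main observation is that \emph{any} family of closed cuffs with the correct statistics on three consecutive hexagons can be filled in, by choosing the three cuffs of a hexagon conditionally independently. This solves the gluing equations exactly. No correction such as the good pants homology of \cite{KM15} is needed, and no rate of mixing is used.

As in \cite{KM12}, the last step is to glue along closed cuffs. The plan of first building a bounded surface that maps onto $F$, and then closing it up, is taken from \cite{LRS26}; see also Masters \cite{Mas08}. Haar measure was used to solve gluing equations for graphs by Woodhouse \cite{Woo21}. Our argument needs $L/G$ to be compact, so it does not recover the cusped case of \cite{LRS26}.

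\vspace{6pt}
\noindent\textbf{Organization.}
Section~\ref{sec:pre} sets up approximate orbits. Section~\ref{sec:hex} introduces closing data and the random hexagon. In Section~\ref{sec:closed} we turn closing data into a closed surface with prescribed image. Section~\ref{sec:lie} constructs closing data in Lie groups and proves Theorems~\ref{main} and~\ref{dense}. Section~\ref{sec:td} does the same in totally disconnected groups and proves Theorems~\ref{model} and~\ref{td}. Injectivity is proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}

Let $L$ be a second countable locally compact group and $G<L$ a uniform lattice. We call the invariant probability measure on $L/G$ \emph{uniform}, and we fix a lift $\tilde x\in L$ of each $x\in L/G$. The letter $U$ denotes a small open neighborhood of $1\in L$. The letters $i,j,k$ always denote $1,2,3$ in some order.

\subsection{The hexagon group}

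Fix a right-angled hexagon in $\mathbb H^2$. Let $r_1,r_2,r_3$ be the reflections in three pairwise nonadjacent sides, called \emph{seams}, and let $s_i$ be the reflection in the side opposite to the $i$-th seam. These six \emph{generators} generate a group $W$ with defining relations
\[
r_i^2=s_i^2=1,\qquad r_is_j=s_jr_i\quad(i\ne j).
\]
Put
\[
W_r=\langle r_1,r_2,r_3\rangle,\qquad D_j=\langle r_i,r_k\rangle,\qquad C_j=D_j\times\langle s_j\rangle .
\]
Counting the letters $r$, or the letters $s$, modulo $2$ gives the \emph{$r$-parity} and the \emph{$s$-parity} on $W$. Their common kernel $W_0<\PSL_2(\R)$ is a surface group of genus two. Thus every surface group is isomorphic to a finite-index subgroup of $W_0$.

Let $\Sigma<W_0$ have finite index, and let $\varphi\colon\Sigma\to L$ be a homomorphism. Both parities descend to the finite set $\Phi=W/\Sigma$. Let $f_0$ be the trivial coset, choose a section $\sigma\colon\Phi\to W$ with $\sigma(f_0)=1$, and set
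\[
\alpha(w,f)=\varphi\bigl(\sigma(wf)^{-1}w\,\sigma(f)\bigr).
\]
Then $\alpha(ww',f)=\alpha(w,w'f)\alpha(w',f)$. Hence $W$ acts on the space of \emph{states} $\Xi=\Phi\times L/G$ by $w(f,x)=(wf,\alpha(w,f)x)$, preserving the uniform measure $\mu$.

\subsection{Approximate orbits}

For a generator $t$, a \emph{$(t,U)$-step} from $(f,x)$ is a state $(tf,y)$ with $y\in U\alpha(t,f)x$.

\begin{definition}
A \emph{$U$-orbit} is a nonempty finite $W$-set $V$ with a map $\xi\colon V\to\Xi$ such that $\xi(tv)$ is a $(t,U)$-step from $\xi(v)$ for all $v\in V$ and all generators $t$.
\end{definition}

Since $G$ is discrete and cocompact, no nontrivial element of $L$ close to $1$ fixes a point of $L/G$. So for small $U$, a step determines a unique $\beta\in U\alpha(t,f)$ with $\beta x=y$. The \emph{holonomy} of the step is
\[
h=\tilde y^{-1}\beta\tilde x\in G.
\]
Along a path we multiply these elements, with later steps on the left. In a $U$-orbit, the product of the elements $\beta$ along a defining relator is close to $1$ and fixes a point of $L/G$, so it is trivial. Therefore $\beta$ and $h$ extend to cocycles on $W\times V$. For $v\in V$, the stabilizer $W_v$ has finite index in a conjugate of $\Sigma$, so it is a surface group. We obtain the \emph{holonomy homomorphism} $h(\cdot,v)\colon W_v\to G$.

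\subsection{Fuchsian representations}\label{sub:fuchs}

Let $L$ be as in Theorem~\ref{main}, with Lie algebra $\g$, Cartan involution $\theta$ and Cartan subspace $\mathfrak a$. We recall the standard construction of a principal $\mathfrak{sl}_2$-triple. For each simple restricted root $\chi$, choose $\mathsf e_\chi\in\g_\chi$ so that $[\mathsf e_\chi,-\theta\mathsf e_\chi]$ is the coroot $\mathsf h_\chi$. Define $\mathsf h\in\mathfrak a$ by $\chi(\mathsf h)=2$ for all simple $\chi$. Then $\mathsf h=\sum c_\chi\mathsf h_\chi$ with $c_\chi>0$. Put $\mathsf e=\sum\sqrt{c_\chi}\,\mathsf e_\chi$. A difference of distinct simple roots is not a root, so $(\mathsf h,\mathsf e,-\theta\mathsf e)$ is an $\mathfrak{sl}_2$-triple.

All eigenvalues of $\operatorname{ad}\mathsf h$ are even, so the triple integrates to $\iota\colon\PSL_2(\R)\to\Ad L$. The image preserves a totally geodesic hyperbolic plane in the symmetric space, all of whose geodesics have the regular type of $\mathsf h$.

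A central extension of a surface group by a finite group $Z$ splits over any subgroup of index divisible by $|Z|$. So there are a finite-index subgroup $\Sigma<W_0$ and a homomorphism $\varphi\colon\Sigma\to L$ with $\Ad\circ\varphi=\iota|_\Sigma$. We call $\varphi$ \emph{Fuchsian}.

\section{The random hexagon}\label{sec:hex}

In this section and the next, $L$, $G$ and $\varphi$ are arbitrary.

\subsection{Closing data}

\begin{definition}
A \emph{$U$-noise} is a family of symmetric Borel probability measures $\kappa_{i,f}$ on $L$, for $1\le i\le3$ and $f\in\Phi$, such that, with $\alpha=\alpha(r_i,f)$,
\begin{enumerate}
\item $1\in\supp\kappa_{i,f}\subset\alpha^{-1}U\alpha$;
\item conjugation by $\alpha$ carries $\kappa_{i,f}$ to $\kappa_{i,r_if}$.
\end{enumerate}
Let $P_i$ be the Markov kernel on $\Xi$ that sends $(f,x)$ to $(r_if,\alpha zx)$, where $z$ has law $\kappa_{i,f}$.
\end{definition}

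The kernel $P_i$ is reversible for $\mu$. Indeed, if $x$ is uniform, then $y=\alpha zx$ is uniform and independent of $z$. Moreover $x=\alpha(r_i,r_if)z'y$, where $z'=\alpha z^{-1}\alpha^{-1}$ has law $\kappa_{i,r_if}$.

Fix $j$ and take $i<k$. The \emph{cuff chain} of type $j$ is the stationary Markov chain $(\xi_m)_{m\in\Z}$, with $\xi_0$ of law $\mu$, that applies $P_i$ at states of even $r$-parity and $P_k$ at states of odd $r$-parity.

The Cayley graph of $D_j$, in which $g$ is joined to $r_ig$ and $r_kg$, is a line. We regard a sequence of states with alternating $r$-parity as a function on $D_j$: place $\xi_0$ at $1$, and let the edge from an even term to the next term be an $r_i$-edge. Right translation by $r_i$ or $r_k$ then shifts the sequence by $\pm1$, according to the parity of $\xi_0$. So stationary random sequences give $D_j$-invariant random functions. By reversibility, the cuff chain read outward from $1$ in either direction uses $P_i$ on $r_i$-edges and $P_k$ on $r_k$-edges.

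A \emph{closed $U$-cuff} of type $j$ and period $n$ is a map $\ell\colon C_j\to\Xi$ that factors through $C_j/\langle(r_ir_k)^n\rangle$, such that $\ell(tg)$ is a $(t,U)$-step from $\ell(g)$ for all $g\in C_j$ and $t\in\{r_i,r_k,s_j\}$. It records states on both sides of a closed curve. The group $C_j$ acts on closed cuffs by $(w\ell)(g)=\ell(gw)$.

\begin{definition}\label{def:data}
\emph{$U$-closing data} consist of a $U$-noise, an integer $n\ge1$, and probability measures $\nu_j$ on the closed $U$-cuffs of type $j$ and period $n$, for $j=1,2,3$, such that
\begin{enumerate}
\item $\nu_j$ is $C_j$-invariant;
\item the values of a $\nu_j$-random cuff at any four consecutive points of $D_j$ have the same joint law as those of the cuff chain.
\end{enumerate}
\end{definition}

Given closing data, we define the \emph{random hexagon} $(\ell_1,\ell_2,\ell_3)$ in three stages. Choose its state $\xi$ with law $\mu$. Choose $\eta_1,\eta_2,\eta_3$ independently, with laws $P_i(\xi,\cdot)$. Finally choose the three cuffs independently, where $\ell_j$ has law $\nu_j$ conditioned on
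\begin{equation}\label{eq:cond}
\ell_j(1)=\xi,\qquad \ell_j(r_i)=\eta_i,\qquad \ell_j(r_k)=\eta_k .
\end{equation}

\begin{lemma}\label{lem:key}
The cuff $\ell_j$ has law $\nu_j$. The cuffs $\ell_j$ and $\ell_k$ are conditionally independent given $(\xi,\eta_i)$, and the pairs $(\ell_j,\ell_k)$ and $(r_i\ell_j,r_i\ell_k)$ have the same law.
\end{lemma}

\begin{proof}
By Definition~\ref{def:data}(2), the triple $(\xi,\eta_i,\eta_k)$ has the law of the values of a $\nu_j$-random cuff at $1,r_i,r_k$. This gives the first claim. Given $(\xi,\eta_i)$, the cuff $\ell_j$ is drawn using only $\eta_k$, and $\ell_k$ is drawn using only $\eta_j$. This gives the second claim.

Thus $(\ell_j,\ell_k)$ is the unique coupling of $\nu_j$ and $\nu_k$ in which the two cuffs agree at $1$ and at $r_i$, and are conditionally independent given these two values. The element $r_i$ preserves $\nu_j$ and $\nu_k$ and exchanges the two values, so it preserves the coupling.
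\end{proof}

To \emph{cross the $i$-th seam} of the random hexagon, replace $\ell_j,\ell_k$ by $r_i\ell_j,r_i\ell_k$. These two cuffs prescribe the three values \eqref{eq:cond} of the third cuff, which we draw afresh from $\nu_i$ conditioned on those values. By Lemma~\ref{lem:key}, the result again has the law of the random hexagon.

\subsection{Tiles and patches}

Partition $L/G$ into finitely many Borel cells, each contained in $Uc$ for some point $c$ of the cell, its \emph{center}. To \emph{round} a state, replace its second coordinate by the center of its cell. Rounded $(t,U)$-steps are $(t,U^+)$-steps for a neighborhood $U^+$ that shrinks to $1$ with $U$. We assume $U$ is so small that the holonomy of $(t,U^+)$-steps is defined.

A \emph{tile} is a value $\tau=(\tau_1,\tau_2,\tau_3)$ taken with positive probability by the rounded random hexagon. There are finitely many tiles, since all cuffs have period $n$. The \emph{state} of $\tau$ is the common value $\tau_j(1)$. Its \emph{$i$-th seam label} and the \emph{opposite} label are
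\[
e=e_i(\tau)=(i;\tau_j,\tau_k),\qquad \bar e=(i;r_i\tau_j,r_i\tau_k).
\]
They are distinct by $r$-parity. Let $h(e)$ be the holonomy of the step from $\tau_j(1)$ to $\tau_j(r_i)$. Then $h(\bar e)=h(e)^{-1}$.

By Lemma~\ref{lem:key} and the $s_j$-invariance of $\nu_j$, the probabilities of the tiles are a positive solution of the \emph{gluing equations}
\begin{equation}\label{eq:glue}
\sum_{e_i(\tau)=e}\wt(\tau)=\sum_{e_i(\tau)=\bar e}\wt(\tau),
\qquad
\sum_{\tau_j=\lambda}\wt(\tau)=\sum_{\tau_j=s_j\lambda}\wt(\tau),
\end{equation}
where $e$ ranges over seam labels and $\lambda$ over rounded cuffs. These are finitely many homogeneous linear equations with integer coefficients. So they have a solution $\wt$ in positive integers, which we fix.

A \emph{patch} is a compact surface obtained from finitely many copies of the hexagon, each labeled by a tile, by identifying some pairs of seams with opposite labels via the identity. It is orientable by $r$-parity. Unglued seams are \emph{free}. A patch is \emph{complete} if it has no free seam, and \emph{open} if every boundary component contains a free seam. A finite cover of a patch is a patch. The \emph{holonomy group} of a connected patch with a base hexagon is the subgroup of $G$ formed by the holonomies of based loops in its dual graph.

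\section{Construction of the closed surface}\label{sec:closed}

We fix $U$-closing data and the resulting tiles. We first show that every open patch can be closed up, and then find open patches with prescribed image.

\subsection{Closing up a patch}

\begin{proposition}\label{prop:close}
Let $R$ be a connected open patch with base hexagon $v$. There is a $U^+$-orbit containing $v$ such that $h(W_v,v)$ contains the holonomy group of $R$.
\end{proposition}

\begin{proof}
\textbf{Step I.} We embed $R$ in a complete patch. By \eqref{eq:glue}, there is a complete patch with $\wt(\tau)$ copies of each tile $\tau$. Each component of a complete patch has a trivalent dual graph. It therefore has a finite cover of genus at least two in which no seam separates, for instance an iterated mod $2$ homology cover. Cutting such a cover along a seam gives a connected patch of positive genus with any prescribed label on a free seam. Attach one such patch to each free seam of $R$, along that seam only.

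Add hexagons until the numbers of copies of the tiles are a multiple of $\wt$. By \eqref{eq:glue}, the free seams can now be paired off, which gives a complete patch $S\supset R$. After passing to a cover of constant degree that is trivial over the component containing $R$, we may assume that all components of $S$ have positive genus.

Let $R^\circ$ be $R$ minus an open collar of $\partial R$. A component of $S\setminus\operatorname{int}R^\circ$ is either a component of $S$ or contains a component of $\partial R$. In the second case it contains one of the attached patches, because $R$ is open. So all these components have positive genus.

\textbf{Step II.} We make all boundary components equally long. Let the boundary component $b$ of $S$ consist of $2m_b$ sides of hexagons, and let $m$ be a common multiple of $n$ and all the $m_b$. We construct a possibly disconnected cover $S'\to S$ of degree $2m$. Take it to be trivial over $R^\circ$, and over $b$ take $2m_b$ circles of degree $m/m_b$. All the prescribed boundary monodromies are even permutations, and every even permutation is a commutator in the symmetric group \cite{Ore51}. Using one handle, we can therefore extend the cover over each component of $S\setminus\operatorname{int}R^\circ$. The complete patch $S'$ contains a copy of $R$, each of its boundary components has $2m$ sides, and its tile counts satisfy \eqref{eq:glue}.

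\textbf{Step III.} We glue the cuffs. Let $V$ be the set of hexagons of $S'$, let $\tau(u)$ be the tile of $u\in V$, and let $r_i$ act on $V$ by crossing the $i$-th seam. The $D_j$-orbits correspond to boundary components, so $D_j$ acts through a free action of $\Delta=D_j/\langle(r_ir_k)^m\rangle$. The map $u\mapsto\tau_j(u)$ is $\Delta$-equivariant.

Write $V=V_0\sqcup V_1$ according to $s$-parity. The equivariant maps $u\mapsto s_j\tau_j(u)$ on $V_0$ and $u\mapsto\tau_j(u)$ on $V_1$ have fibers of equal size, by the second equation in \eqref{eq:glue}. The stabilizer in $\Delta$ of a rounded cuff acts freely on both fibers over it, so there is an equivariant bijection between these fibers. Choose one for each $\Delta$-orbit of rounded cuffs and translate it by $\Delta$. We obtain a $D_j$-equivariant bijection $s_j\colon V_0\to V_1$ with
\[
\tau_j(s_ju)=s_j\tau_j(u).
\]
Extend it to an involution of $V$. All defining relations of $W$ now hold on $V$. Let $\xi(u)$ be the state of $\tau(u)$. For $t\in\{r_i,r_k,s_j\}$ we have $\xi(tu)=\tau_j(u)(t)$, which is a $(t,U^+)$-step from $\xi(u)$. So $V$ is a $U^+$-orbit. Every based loop in $R$ gives an element of $W_v$ with the same holonomy.
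\end{proof}

The following theorem is proved in Appendix~\ref{app}.

\begin{theorem}\label{thm:inj}
Suppose that $\varphi$ is Fuchsian, or that $L$ acts on a graph as in Theorem~\ref{td} and the orbit map of $\varphi$ is a quasi-isometric embedding. If $U$ is small enough, then every holonomy homomorphism of a $U$-orbit is injective, and its orbit map is a quasi-isometric embedding. In the Fuchsian case it is Anosov.
\end{theorem}

\subsection{Patches with prescribed image}

Let $\Phi_0=W_rf_0$. In this subsection we use only tiles whose states lie over $\Phi_0$. We say that the noise is \emph{generating} if $\varphi(W_r\cap\Sigma)$, $\supp\kappa_{1,f_0}$ and $\supp\kappa_{2,f_0}$ together generate a dense subgroup of $L$.

\begin{proposition}\label{prop:onto}
Let $\rho\colon G\to F$ be an epimorphism onto a finitely generated group, with kernel $N$. Suppose that the noise is generating, and that every element of $\varphi(\Sigma)$ has a relatively compact orbit in $L/N$. Then every connected open patch over $\Phi_0$ is contained in a connected open patch whose holonomy group maps onto $F$.
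\end{proposition}

The condition on orbits is automatic when $F$ is finite. Note that the tiles do not depend on $\rho$.

We first fix some notation. A point of $L/N$ lying over the cell with center $c$ can be written as $u\tilde cgN$ with $u\in U$ and $g\in G$, where $u$ and $gN$ are unique. Its \emph{level} is $\rho(g)$. Steps of $P_i$ lift to $\Phi_0\times L/N$ by using the same element $z$, and the lifted kernel is reversible for the invariant measure. If the rounded step has holonomy $h$, then the lifted step changes the level from $a$ to $\rho(h)a$. Indeed, if $\alpha zu\,c=u'c'$ with $u'\in U$ and $c'$ the new center, then $\beta=u'^{-1}\alpha zu$, and so $\alpha zu\tilde cg=u'\tilde c'hg$.

Let $\mathcal T$ be the graph whose vertices are the pairs $(\tau,a)$ of a tile and a level. Join $(\tau,a)$ to $(\tau',\rho(h(e))a)$ whenever $e$ is a seam label of $\tau$ and $\bar e$ is a seam label of $\tau'$.

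\begin{lemma}\label{lem:conn}
If the noise is generating, then $\mathcal T$ is connected.
\end{lemma}

\begin{proof}
For $\hat\xi\in\Phi_0\times L/N$, draw the random hexagon whose state $\xi$ is the projection of $\hat\xi$. Its tile and the level of $\hat\xi$ form a vertex of $\mathcal T$. Let $Y$ indicate whether this vertex lies in a given component. All statements below hold for almost every $\hat\xi$ and are conditional on $\hat\xi$, so it does not matter that $L/N$ may have infinite measure.

Two vertices with the same level and the same $i$-th seam label have a common neighbor. So for each $i$, the variable $Y$ is determined by $\hat\xi,\ell_j,\ell_k$. The three cuffs are independent given $\hat\xi,\eta_1,\eta_2,\eta_3$, and $Y$ can be computed without any one of them. Hence $Y$ is a function of $\hat\xi,\eta_1,\eta_2,\eta_3$.

Crossing the $i$-th seam preserves both the measure and the value of $Y$. So $Y$ is also a function of $\hat\xi,\eta_i,\ell_j(r_kr_i),\ell_k(r_jr_i)$. Given $(\hat\xi,\eta_i)$, the pair $(\ell_j(r_kr_i),\ell_k(r_jr_i))$ is independent of $(\eta_k,\eta_j)=(\ell_j(r_k),\ell_k(r_j))$. This follows from Lemma~\ref{lem:key} and the Markov property of the cuffs on four consecutive points. Therefore $Y$ is a function of $(\hat\xi,\eta_i)$. This holds for every $i$, and the $\eta_i$ are independent given $\hat\xi$. So $Y=y(\hat\xi)$ for a measurable function $y$, and
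\[
y\bigl(r_if,\alpha(r_i,f)z\hat x\bigr)=y(f,\hat x)\qquad\text{for almost every }\hat x\in L/N
\]
and $\kappa_{i,f}$-almost every $z$. The action of $L$ on $L^\infty(L/N)$ is weak-$*$ continuous, so the identity holds for every $z\in\supp\kappa_{i,f}$. Taking $z=1$ shows that $y$ is $W_r$-invariant. It follows that $y(f_0,\cdot)$ is invariant under $\varphi(W_r\cap\Sigma)$ and each $\supp\kappa_{i,f_0}$, and hence under $L$. Thus $y$ is constant. Every vertex of $\mathcal T$ occurs with positive measure, so the given component is all of $\mathcal T$.
\end{proof}

A \emph{route} is a sequence $e_1,\dots,e_m$ of seam labels such that, for each $p<m$, the labels $\bar e_p$ and $e_{p+1}$ belong to two different seams of some tile. Thus a route lists the seams crossed by a strip of hexagons. Given such a route and $a\in F$, write
\[
(e_1,a)\to\bigl(e_m,\ \rho(h(e_{m-1})\cdots h(e_1))\,a\bigr).
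\]
This relation is transitive and commutes with right multiplication of levels. The \emph{reverse} of $(e,a)$ is $(e,a)^*=(\bar e,\rho(h(e))a)$. Reading a route backward shows that $\mathbf e\to\mathbf e'$ implies $\mathbf e'^*\to\mathbf e^*$.

\begin{lemma}\label{lem:loop}
Under the hypotheses of Proposition~\ref{prop:onto}, there is a route with $m>1$, $e_m=e_1$ and $h(e_{m-1})\cdots h(e_1)\in N$.
\end{lemma}

\begin{proof}
Starting from a random hexagon $H_0$, cross the seams $1,2,3,1,2,3,\dots$ to obtain random hexagons $H_1,H_2,\dots$. Almost surely they all round to tiles, so the seams crossed form an infinite route.

We claim that their states $\xi_0,\xi_1,\dots$ form the Markov chain with kernels $P_1,P_2,P_3,P_1,\dots$. The states $\xi_0,\xi_1,\xi_2$ are consecutive values of one cuff of $H_0$. For $p\ge0$, the freshly drawn cuff of $H_{p+1}$ passes through the next two seams, so $\xi_{p+1},\xi_{p+2},\xi_{p+3}$ are consecutive values of it. It was conditioned on three consecutive values, determined by $H_p$, of which the last two are $\xi_{p+1}$ and $\xi_{p+2}$. By Definition~\ref{def:data}(2), the law of $\xi_{p+3}$ given $H_0,\dots,H_p$ is one step of the appropriate kernel from $\xi_{p+2}$. This proves the claim.

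Some positive power $\delta$ of $r_3r_2r_1$ lies in $\Sigma$. Choose $\hat x\in L/N$ with relatively compact $\varphi(\delta)$-orbit. The trajectory from $(f_0,\hat x)$ with all $z=1$ stays in the interior of a compact subset of $\Phi_0\times L/N$, which meets only finitely many levels. Since $1$ lies in the support of the noise, the lifted chain stays in this set for any prescribed time with positive measure. So some seam label is crossed twice at the same level. The part of the route between these two crossings is as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onto}]
We first show that $\mathbf e\to\mathbf e'$ for any two pairs of a seam label and a level. It suffices to show that $\mathbf e\to\mathbf e^*$ for all $\mathbf e$. Indeed, if $e,e'$ label different seams of one tile, then $(e,a)^*\to(e',a)$, and the claim then follows from Lemma~\ref{lem:conn}.

Ignore levels for a moment. Every seam label occurs in a complete patch. Delete the corresponding edge from the trivalent dual graph. The component containing its terminal vertex has a cycle, so we can cross the edge, walk to the cycle, go around it, and return across the edge without backtracking. Hence there is a route from $e$ to $\bar e$. By the previous paragraph, applied to the trivial quotient, there is a route from any seam label to any other.

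Now close up the route of Lemma~\ref{lem:loop} to a cyclic strip, and let $e_0$ label the third seam of one of its hexagons. Entering through this seam, going once around, and leaving through the same seam shows that $(\bar e_0,a)\to(\bar e_0,a)^*$ for every $a$. Given $\mathbf e$, choose $a$ with $\mathbf e\to(\bar e_0,a)$. Then $\mathbf e\to(\bar e_0,a)\to(\bar e_0,a)^*\to\mathbf e^*$, as desired.

Let $R$ be the given patch. After attaching one hexagon if necessary, it has two free seams, with labels $e$ and $e'$. A route from $e$ to $\bar e'$ gives a strip that can be glued between them. By what we have shown, we can prescribe the image of its holonomy in $F$, and also require that it cross seams of all three indices. So the enlarged patch has a based loop with any prescribed image in $F$.

The enlarged patch is still open. A new boundary component without free seams would run along the whole strip, whereas such a component meets seams of only two indices. We repeat this step once for each generator of $F$.
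\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{dense}}\label{sec:lie}

In this section $L$ is as in Theorem~\ref{main} and $\varphi$ is Fuchsian.

\begin{proposition}\label{prop:lie}
For every $U$, there are $U$-closing data whose noise is generating.
\end{proposition}

\subsection{Bending along the seams}

The noise is a random version of bending in the sense of Johnson--Millson \cite{JM87}. Let $A_i\subset\mathbb H^2$ be the line fixed by $r_i$; it is preserved by $E_i=\langle r_i,s_j,s_k\rangle$. Let $\mathsf h_{i,f}\in\g$ generate the image under $\iota$ of the translations along $\sigma(f)^{-1}A_i$. Let $Z_{i,f}<L$ be the connected subgroup whose Lie algebra is the centralizer of $\mathsf h_{i,f}$.

\begin{lemma}\label{lem:gen}
The groups $Z_{i,f}$ and $Z_{k,f}$ generate $L$.
\end{lemma}

\begin{proof}
The lines $A_i$ and $A_k$ have no common endpoint, so $\mathsf h_{i,f}$ and $\mathsf h_{k,f}$ generate the principal $\mathfrak{sl}_2$. The subalgebra generated by their centralizers is therefore an $\mathfrak{sl}_2$-submodule of $\g$ containing the zero weight space of $\mathsf h_{i,f}$. Every irreducible summand of $\g$ has even weights, so it meets this weight space nontrivially. Hence the subalgebra is $\g$.
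\end{proof}

For $w\in E_i$, conjugation by $\alpha(w,f)$ carries $Z_{i,f}$ to $Z_{i,wf}$. If $wf=f$, then $w\in E_i\cap W_0=\langle s_js_k\rangle$ is a translation along $A_i$, and this conjugation is the identity on $Z_{i,f}$. For one point $f$ in each $E_i$-orbit, choose a symmetric probability measure $\kappa_{i,f}$ on $Z_{i,f}$ with small support and with a continuous density that is positive at $1$. Transport it over the orbit by these conjugations.

This defines a $U$-noise, which is generating by Lemma~\ref{lem:gen}. Since $s_j\in E_i$ commutes with $r_i$ and transports the noise,
\begin{equation}\label{eq:comm}
\text{the map } s_j\colon\Xi\to\Xi\text{ commutes with the kernels }P_i\text{ and }P_k.
\end{equation}

\subsection{Closing the cuff chain}

Fix $j$ and a point $f\in\Phi$ of even $r$-parity. Let $q$ be the size of its $D_j$-orbit, so that the cuff chain returns to $\{f\}\times L/G$ every $q$ steps.

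\begin{lemma}\label{lem:doeblin}
There are $c>0$ and a multiple $b_0$ of $q$ such that, from any initial state $(f,x)$, the law of the cuff chain after $b_0$ steps is at least $c$ times the uniform measure on $\{f\}\times L/G$.
\end{lemma}

\begin{proof}
In $q$ steps, $x$ is multiplied by $\gamma z_q\cdots z_1$. Here $\gamma=\alpha((r_kr_i)^{q/2},f)$, and the $z_p$ are independent random elements of groups $Z_p$, each conjugate to one of the groups above. The pair $(Z_1,Z_2)$ is conjugate to $(Z_{i,r_if},Z_{k,r_if})$, so the set $Y=Z_q\cdots Z_1$ generates $L$.

Let $Y_m$ be the Zariski closure of $\Ad((\gamma Y)^m)$ in the complex adjoint group. It is irreducible, and $\Ad(\gamma y)Y_m\subset Y_{m+1}$ for all $y\in Y$. Choose $m$ with $\dim Y_m=\dim Y_{m+1}$. Then all these inclusions are equalities. Since $1\in Y$, we get $\Ad(y)Y_m=Y_m$ for all $y\in Y$. So $Y_m$ is the whole group.

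Each $\Ad Z_p$ is Zariski dense in a connected algebraic group whose Lie algebra is the complexification of its own. By generic smoothness, the product map for $m$ rounds,
\[
(Z_q\times\dots\times Z_1)^m\longrightarrow L,
\]
is therefore a submersion at points arbitrarily close to the identity. It follows that the law of this product dominates a positive multiple of $\psi(g)\,dg$, for some continuous compactly supported probability density $\psi$ on $L$.

The operator $\mathcal Au(x)=\int\psi(g)u(gx)\,dg$ on $L^2(L/G)$ has a continuous kernel. So it is compact, and its norm on the functions of mean zero is attained at some unit vector $u$. If this norm were $1$, the translates of $u$ by the elements of the open set $\{\psi>0\}$ would coincide. Since $L$ is connected, $u$ would be constant, which is absurd. Hence the norm is less than $1$, and the kernel of $\mathcal A^p$ converges uniformly to $1$. For large $p$ it is at least $1/2$, and we take $b_0=pmq$.
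\end{proof}

The next lemma uses the classical splitting of a Doeblin kernel.

\begin{lemma}\label{lem:cycle}
Let $T$ be a Markov kernel on a standard Borel space. Let $\pi$ be a probability measure with $\pi T^{b_0}=\pi$ and $T^{b_0}(\omega,\cdot)\ge c\pi$ for $\pi$-almost every $\omega$, where $c>0$. Then for some multiple $b$ of $b_0$ there is a random closed path of length $3b$ with the following property. A uniformly chosen transition of it has the same law as a uniformly chosen transition among the first $b$ steps of the chain started from $\pi$.
\end{lemma}

\begin{proof}
We may assume $c<1$ and write $T^{b_0}=c\pi+(1-c)T'$ with $\pi T'=\pi$. Taking powers gives $T^{b}\ge\frac23\pi$ for some multiple $b$ of $b_0$. Let $\Pi$ be the law of $(\omega_0,\dots,\omega_b)$ with $\omega_0$ of law $\pi$, and let $\Pi_{\omega,\omega'}$ be its conditional law given the endpoints. The law of the endpoints is at least $\frac23\pi\otimes\pi$. Hence
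\[
\Pi=\tfrac23\Pi_0+\tfrac13\Pi_1,\qquad \Pi_0=\iint\Pi_{\omega,\omega'}\,d\pi(\omega)\,d\pi(\omega'),
\]
where $\Pi_1$ is a probability measure under which each endpoint has law $\pi$.

Draw a path from $\Pi_1$, running from $\omega$ to $\omega'$, and draw an independent point $\omega''$ from $\pi$. Append a path drawn from $\Pi_{\omega',\omega''}$ and then one drawn from $\Pi_{\omega'',\omega}$. The result is closed. Its three pieces have laws $\Pi_1,\Pi_0,\Pi_0$, whose average is $\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie}]
Start the cuff chain from the uniform measure on $\{f\}\times L/G$. The triples $\omega_m=(\xi_m,\xi_{m+1},\xi_{m+2})$ form a Markov chain whose transitions record four consecutive states. By Lemma~\ref{lem:doeblin}, it satisfies the hypothesis of Lemma~\ref{lem:cycle} with $b_0+q$ in place of $b_0$. Take the closed path given by that lemma and choose its origin uniformly. Then mix over the $D_j$-orbits in $\Phi$, with weights proportional to their sizes.

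We obtain a stationary sequence of states, of bounded period, whose law on four consecutive terms is that of the cuff chain. Regard it as a function $\ell$ on $D_j$, and extend it to $C_j$ by $\ell(s_jg)=s_j(\ell(g))$. By reversibility and \eqref{eq:comm}, $\ell$ is almost surely a closed $U$-cuff, and both $\ell$ and $s_j\ell$ satisfy Definition~\ref{def:data}(2). Let $\nu_j$ be the average of their laws, and let $n$ be a common multiple of all the periods.
\end{proof}

\subsection{Prescribing the quotient}

Fix the closing data of Proposition~\ref{prop:lie}, with $U$ so small that Theorem~\ref{thm:inj} applies to $U^+$.

\begin{proof}[Proof of Theorem~\ref{main}]
The group $F$ is finitely generated because $G$ is. We check the condition on orbits in Proposition~\ref{prop:onto} when $L$ has rank one and $N=\ker\rho$ is infinite.

Since $G$ is hyperbolic, $N$ contains an element $g$ of infinite order, which translates a geodesic of the symmetric space. Let $L_g<L$ be the stabilizer of this oriented geodesic, so that $L_g/\langle g\rangle$ is compact. For $\delta\in\Sigma\setminus\{1\}$, the element $\varphi(\delta)$ also translates a geodesic. As $L$ is transitive on oriented geodesics, $\varphi(\delta)\in yL_gy^{-1}$ for some $y\in L$. The $\varphi(\delta)$-orbit of $yN$ then lies in the compact set $yL_gN/N$.

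Apply Proposition~\ref{prop:onto} to a single hexagon, and close up the resulting patch by Proposition~\ref{prop:close}. The group $H=h(W_v,v)$ maps onto $F$, and it is an Anosov surface subgroup by Theorem~\ref{thm:inj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
The group $L=\mathbf G(\R)$ is connected with finite center, and $G$ is a uniform lattice in it. Fix a prime $p$. The closure $G_p$ of $G$ in $\mathbf G(\Q_p)$ is a compact $p$-adic Lie group, so its Frattini quotient is finite. By Proposition~\ref{prop:onto}, there is a connected open patch $R_1$ whose holonomy group $K$ maps onto this quotient. Then $K$ is dense in $G_p$. So $K$ has the same Zariski closure as $G$, which is $\mathbf G$ by Borel's density theorem.

By strong approximation \cite[Theorem~5.4]{Nor87}, a finitely generated Zariski dense subgroup of $G$ has open closure in the congruence completion of $G$. If the congruence kernel is finite, its closure in the profinite completion has finite index, so it is open as well. In either completion, let $O$ be an open normal subgroup contained in the closure of $K$.

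By Proposition~\ref{prop:onto} again, $R_1$ lies in a connected open patch $R_2$ whose holonomy group maps onto the finite group $G/(G\cap O)$. Closing up $R_2$ gives an Anosov surface subgroup $H$ that contains $K$ and maps onto $G/(G\cap O)$. The closure of $H$ contains $O$, so it is the whole completion.
\end{proof}

\section{Application to hyperbolic groups}\label{sec:td}

In this section $L$ is totally disconnected. We no longer need any hypothesis on $\varphi$.

\begin{proposition}\label{prop:td}
For every homomorphism $\varphi\colon\Sigma\to L$ and every $U$, there are $U$-closing data in which each $\kappa_{i,f}$ is the Haar measure of a compact open subgroup.
\end{proposition}

This noise need not satisfy \eqref{eq:comm}. We match the two sides of a cuff by a shadowing lemma instead.

\begin{lemma}\label{lem:tidy}
For $\gamma\in L$, there are arbitrarily small compact open subgroups $O<L$ with the following property. For any $u_1,\dots,u_m\in O$ there is $w\in L$ such that
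\[
u_p\gamma\cdots u_1\gamma\in O\gamma^pw\qquad(0\le p\le m).
\]
\end{lemma}

\begin{proof}
By Willis \cite[Lemma~1]{Wil94}, every compact open subgroup contains a compact open subgroup $O$ with $O=O_-O_+$, where $O_\pm=\bigcap_{p\ge0}\gamma^{\pm p}O\gamma^{\mp p}$. We argue by induction, taking $w=1$ for $m=0$. Suppose $w$ works for $m$, and write $u_m\gamma\cdots u_1\gamma=o_-o_+\gamma^mw$ with $o_\pm\in O_\pm$. Put $w'=\gamma^{-m}o_+\gamma^mw$. Then $O\gamma^pw'=O\gamma^pw$ for $p\le m$, and
\[
u_{m+1}\gamma\,o_-o_+\gamma^mw=u_{m+1}(\gamma o_-\gamma^{-1})\,\gamma^{m+1}w'\in O\gamma^{m+1}w'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:td}]
For each $j$ and each $D_j$-orbit of even $s$-parity in $\Phi$, choose a point $f$ of even $r$-parity in the orbit. Let $q$ be the size of the orbit, put $\gamma=\alpha((r_kr_i)^{q/2},f)$, and choose a small subgroup $O$ for $\gamma$ by Lemma~\ref{lem:tidy}. After these finitely many choices, choose much smaller compact open subgroups $K_{i,f'}$, for all $i$ and $f'\in\Phi$, such that $\alpha(r_i,f')$ conjugates $K_{i,f'}$ to $K_{i,r_if'}$. Their Haar measures form a $U$-noise.

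\textbf{Step I.} We couple the two sides of a cuff. Let $\xi_m=(f_m,x_m)$ and $\xi'_m=(s_jf_m,x'_m)$ be cuff chains conditioned to lie over $f$ and $s_jf$ at time $0$. Put
\[
y_p=x_{pq},\qquad y'_p=\alpha(s_j,f)^{-1}x'_{pq}.
\]
Since $s_j$ commutes with $D_j$, each of these sequences starts from a uniform point and evolves by multiplication by elements $u_p\gamma$. The $u_p$ lie in $O$ and are independent of the starting point.

Condition on $u_1,\dots,u_m$. By Lemma~\ref{lem:tidy}, $Oy_p=O\gamma^pwy_0$ for $0\le p\le m$, and $wy_0$ is uniform. So the stationary sequence $(Oy_p)_{p\in\Z}$ in $O\backslash L/G$ has the law of $(O\gamma^py)_{p\in\Z}$ for uniform $y$. The same is true of $(Oy'_p)_{p\in\Z}$.

Couple the two chains so that these two sequences agree and the chains are conditionally independent given them. This coupling is invariant under the shift by $q$. Shifting by a uniform element of $\{0,\dots,q-1\}$ makes it stationary. Since $y'_p\in Oy_p$ for all $p$, the state $\xi'_m$ is an $(s_j,U')$-step from $\xi_m$ for every $m$, where $U'$ is as small as we like if $O$ and the noise groups are small.

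\textbf{Step II.} We make the coupling periodic. Write the $m$-th step as $x_{m+1}=\alpha_mz_mx_m$, with $z_m$ uniform in the noise group $K_m$. Its \emph{label} is $\lambda_m=(f_m,K_mx_m)$. There are finitely many possible labels. Given the past, $x_{m+1}$ is uniform in the open set $\alpha_mK_mx_m$, which depends only on $\lambda_m$. Hence, given all the labels, the points $x_m$ are independent, and $x_m$ is uniform in
\begin{equation}\label{eq:set}
\alpha_{m-1}K_{m-1}x_{m-1}\cap K_mx_m,
\end{equation}
a set determined by $\lambda_{m-1}$ and $\lambda_m$. Define $\lambda'_m$ in the same way.

The sequence $(\lambda_m,\lambda'_m)$ is stationary and takes finitely many values. Its law on five consecutive terms is a nonnegative circulation on the finite directed graph whose vertices are words of length four and whose edges are words of length five. A circulation is a sum of cycles. So there is a stationary sequence of pairs of labels with the same law on five consecutive terms and with a fixed period $2n\ge4$.

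Given this periodic sequence, draw a state on each side for each residue modulo $2n$, independently and uniformly from the set \eqref{eq:set} specified by the labels. On each side, four consecutive states have the law of the cuff chain over the corresponding orbit. Two states with the same label differ by an element of a noise group. So by Step~I the states on opposite sides are $(s_j,U)$-steps from each other.

Placing the two sides on $D_j$ and $s_jD_j$ gives a $D_j$-invariant random closed $U$-cuff. To obtain $\nu_j$, mix over the orbits with weights proportional to their sizes, and then average over $\langle s_j\rangle$. Finally, replace the periods by a common multiple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{td}]
Let $\varphi$ be an isomorphism from a finite-index subgroup $\Sigma<W_0$ onto the given surface subgroup of $L$. Take the closing data of Proposition~\ref{prop:td} with $U$ small. Proposition~\ref{prop:close}, applied to a single hexagon, and Theorem~\ref{thm:inj} give the first assertion.

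The subgroup generated by $\varphi(W_r\cap\Sigma)$ and $K_{1,f_0}$ is open and has unbounded orbits. If every proper open subgroup is compact, it is $L$, so the noise is generating. The second assertion follows by applying Proposition~\ref{prop:onto} before closing up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
Let $G_1$ and $G_2$ act geometrically on $X$, and suppose that $G_1$ contains a quasiconvex surface subgroup. Then $\operatorname{Isom}(X)$ is a nonamenable hyperbolic locally compact group. Such a group has a compact normal subgroup whose quotient $L$ is either totally disconnected, or a Lie group with finitely many components whose identity component is simple, center-free and of rank one \cite[Section~5]{CCMT15}. The maps $G_1\to L$ and $G_2\to L$ have finite kernels, and their images are uniform lattices.

In the Lie case, apply Theorem~\ref{main} to the intersection of the image of $G_2$ with the identity component. In the totally disconnected case, $L$ acts on its Cayley--Abels graph, which is locally finite and quasi-isometric to $X$. The surface subgroup of $G_1$ embeds in $L$ with quasi-isometric orbit map, so Theorem~\ref{td} applies.

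In both cases, the image of $G_2$ contains a quasiconvex surface subgroup. Its preimage in $G_2$ is an extension of a surface group by a finite group. Passing to the centralizer of the finite group, and then splitting the central extension as in Section~\ref{sub:fuchs}, we find a surface subgroup of finite index in the preimage. It is quasiconvex in $G_2$.
\end{proof}

\appendix

\section{Injectivity of the holonomy}\label{app}

We use the local-to-global principle. In a hyperbolic space it states that, for given quasigeodesic constants, there is a scale $S$ such that a path is a uniform quasigeodesic whenever all its subpaths of length at most $S$ are quasigeodesics with those constants \cite[Chapter~3]{CDP90}. In a symmetric space of noncompact type, the same holds for Morse quasigeodesics \cite[Theorem~7.18]{KLP14}.

We need two further facts about the latter. A uniform quasigeodesic whose subpaths stay uniformly close to geodesic segments of a fixed regular type is uniformly Morse. Along a uniform Morse quasigeodesic, every simple root of the vector-valued distance between the endpoints grows at least linearly in the length.

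\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Let $o$ be a vertex of the graph, or a point of the invariant plane of Section~\ref{sub:fuchs}. In the Fuchsian case, read ``quasigeodesic'' below as ``Morse quasigeodesic'' for paths in the symmetric space.

Let $w=t_m\cdots t_1$ be a geodesic word in $W$, and put $w_p=t_p\cdots t_1$. For every $f\in\Phi$, the points
\[
\alpha(w_p,f)^{-1}o=\varphi\bigl(\sigma(f)^{-1}t_1\cdots t_p\,\sigma(w_pf)\bigr)o,\qquad 0\le p\le m,
\]
form a quasigeodesic with constants independent of $w$ and $f$. In the Fuchsian case this follows from the Morse lemma in the invariant plane. Enlarge the constants so that they also apply to every sequence within distance $1$ of these, and let $S$ be the corresponding scale.

By continuity, we can choose $U$ so small that in every $U$-orbit
\[
d\bigl(\beta(w',u)^{-1}o,\ \alpha(w',f)^{-1}o\bigr)\le1
\]
whenever $|w'|\le S$ and $\xi(u)$ lies over $f$. Consider the points $o_p=\beta(w_p,v)^{-1}o$. By the cocycle identity, the isometry $\beta(w_p,v)$ carries $o_{p+l}$ to $\beta(t_{p+l}\cdots t_{p+1},w_pv)^{-1}o$. So every subpath of length at most $S$ is a quasigeodesic with the chosen constants. By the local-to-global principle, $(o_p)$ is a uniform quasigeodesic. Hence
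\[
d(o,\beta(w,v)o)\ge c|w|-C
\]
for constants $c,C>0$ independent of $w$. In the Fuchsian case, such a bound holds for every simple root of the Cartan projection of $\beta(w,v)$.

On $W_v$, the homomorphisms $\beta(\cdot,v)$ and $h(\cdot,v)$ are conjugate in $L$. So the orbit map of the holonomy is a quasi-isometric embedding. Its kernel is finite, and hence trivial because $W_v$ is torsion-free. In the Fuchsian case the image is undistorted and uniformly regular, which is equivalent to being Anosov \cite{KLP18}.
\end{proof}

\end{document}
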